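# Every hyperbolic group is a discrete quasiconformal group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every word hyperbolic group has a faithful, discrete, uniformly quasiconformal action on the round sphere $S^N$ for all large $N$. This answers a question of M. Kapovich. In particular, there are infinite discrete quasiconformal groups with property (T). The action extends to a uniformly bi-Lipschitz action on $\mathbb H^{N+1}$.

## 1. Introduction

A group of homeomorphisms of $S^N$ is *uniformly quasiconformal* if its elements are quasiconformal with a common bound on the dilatation. In his problem list [Ka1], Kapovich asks whether every hyperbolic group has a discrete uniformly quasiconformal action on some sphere. Property (T) was the expected obstruction, because a discrete Möbius group with property (T) is finite.

**Previous results.**

- A uniformly quasiconformal group on $S^2$ is conjugate to a Möbius group (Sullivan, Tukia). The same holds on $S^N$, $N\ge3$, if the action on triples is cocompact [Tu2].
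- For $N\ge3$ there are uniformly quasiconformal groups that are not quasiconformally conjugate to Möbius groups (Tukia [Tu1]), including discrete ones (Martin [Ma], Freedman–Skora [FS]). See the survey [Ka2] for further examples.
- Every hyperbolic group $G$ embeds quasi-isometrically in some $\mathbb H^{n+1}$ (Bonk–Schramm [BS]). This gives a uniformly quasi-Möbius action, but only on a compact subset of $S^n$.
- A torsion-free hyperbolic group acts on a closed ball, properly and cocompactly away from a copy of $\partial G$ in the boundary sphere (Farrell–Lafont [FL]). That action is topological, with no distortion bound.

We obtain a uniform distortion bound on the whole sphere. We also allow torsion and prescribe the limit set. Regard $\mathbb H^{n+1}\subset\mathbb H^{N+1}$ and $S^n\subset S^N$ in the standard way.

**Theorem A.** *Let $G$ be an infinite hyperbolic group, let $f:G\to\mathbb H^{n+1}$ be a quasi-isometric embedding, and put $\Lambda=\partial f(\partial G)\subset S^n$. For every sufficiently large $N$, the group $G$ acts on the closed ball $\mathbb H^{N+1}\cup S^N$ by orientation-preserving homeomorphisms so that:*

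1. *The action on $S^N$ is faithful and uniformly quasiconformal. On $\Lambda$ it is the boundary action of $G$, transported by $\partial f$.*
2. *The action on the complement of $\Lambda$ is properly discontinuous and cocompact, and the limit set is $\Lambda$.*
3. *The action on $\mathbb H^{N+1}$ is uniformly bi-Lipschitz, and each orbit map is at bounded distance from $f$.*

An embedding $f$ always exists by [BS, Theorem 1.1], and finite groups act orthogonally. So Kapovich's question has a positive answer.

**Corollary.** *Every hyperbolic group is isomorphic to a discrete uniformly quasiconformal group on some sphere. In particular, there are infinite finitely presented groups of this kind with property (T), and there are nonlinear ones.*

For the last sentence, use cocompact lattices in $\mathrm{Sp}(2,1)$ and the nonlinear hyperbolic groups of [Ka3]. The dimension must depend on $G$, since $\partial G$ embeds in $S^N$. We do not estimate it.

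The proof also gives an extension theorem for a single map. A map is *power quasisymmetric* if it is $\eta$-quasisymmetric with $\eta(t)=C\max(t^\alpha,t^{1/\alpha})$.

**Theorem B.** *Let $E\subset\mathbb R^n$ be bounded. An embedding $\varphi:E\to\mathbb R^n$ extends to a quasiconformal homeomorphism of some $\mathbb R^N$ if and only if it is power quasisymmetric.*

**Method.** Vellis [Ve] extends quasisymmetric maps from relatively connected subsets of $\mathbb R$ by building a bridge over each gap in an extra coordinate direction. A greedy colouring gives nearby gaps different directions, so finitely many directions suffice.

We apply this idea to the vertices of a Rips complex of $G$. The colour coordinates thicken the complex to a manifold $U$. We show that $U$ is bi-Lipschitz homeomorphic to a neighbourhood of $f(G)$ once both are multiplied by cubes (Sections 3–5). This step is in the spirit of Klee's trick and Mazur's stable equivalence.

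The colouring is not $G$-invariant. We correct this with a uniformly Lipschitz cocycle of orthogonal matrices, which makes $G$ act on $U$ (Section 6). Finally, the boundary of the stabilised neighbourhood is $S^N\setminus\Lambda$, with a metric bi-Lipschitz to a conformal one (Section 7).

## 2. Preliminaries

A continuous map is called *Lipschitz* if it multiplies lengths of paths by at most a constant. *Bi-Lipschitz* has the corresponding meaning. Polytopes are compact and convex in the Euclidean sense. We use the Morse lemma and other standard facts about hyperbolic spaces freely [BH].

Write $\mathbb H=\mathbb H^{n+1}=\{(u,t):u\in\mathbb R^n,\ t>0\}$ and $o=(0,1)$. Hyperbolic balls are Euclidean balls, hence convex. For $p=(u,t)$, the affine map $\alpha_p(q)=tq+(u,0)$ is an isometry of $\mathbb H$ taking $o$ to $p$. The net $\mathcal N=\{2^j(m,1):j\in\mathbb Z,\ m\in\mathbb Z^n\}$ is coarsely dense, and

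$$\{\alpha_p^{-1}\alpha_{p'}:p,p'\in\mathcal N,\ d(p,p')\le r\}\ \text{ is finite for every } r.\tag{2.1}$$

Put $I=[-2,2]$. A family of polytopes in $\mathbb H\times I^k$, $k\ge0$, has *finite type* if every member is $(\alpha_p\times\mathrm{id})(P)$, with $p\in\mathcal N$ and $P$ in a fixed finite list. A triangulation whose simplices form a family of finite type has bounded valence. Its product metric is bi-Lipschitz to the metric in which all simplices are regular with unit edges.

**Lemma 2.1.** *Given a family of finite type, $\mathbb H\times I^k$ has a triangulation of finite type in which every member is a subcomplex.*

*Proof.* Partition $\mathbb H$ into the cells $F\times(2^j,2^{j+1})$ and $F\times\{2^{j+1}\}$, where $F$ is an open face of the grid $2^j\mathbb Z^n$. Multiply these by the open faces of $I^k$. The closure of each cell is a union of cells.

Fix defining hyperplanes for the polytopes in the finite list, and transport them to the members. Cut each cell $\sigma$ by the hyperplanes of all members that meet a cell whose closure contains $\sigma$. Cells in $\bar\sigma$ are cut by at least these hyperplanes. Hence the closure of each piece is a union of pieces, and so is each member.

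Triangulate the pieces in order of increasing dimension, coning from their centroids. The result in a cell depends only on the cells and members within a bounded distance. By (2.1), there are finitely many such configurations up to the maps $\alpha_p$. ∎

We write $Y\searrow Y_0$ for a PL collapse [RS]. The following facts about compact polyhedra are standard.

- **(C1)** A cone collapses to any subcone. If $Y\searrow Y_0$, then $v*Y\searrow Y\cup(v*Y_0)$.
- **(C2)** If $Y\searrow Y_0$ and $e$ is a simplex, then $e\times Y\searrow(\partial e\times Y)\cup(e\times Y_0)$.

**Lemma 2.2.** *Let $\pi:P\to e$ be an affine map of a polytope onto a simplex, with an affine section $\sigma$. Then $P\searrow\pi^{-1}(\partial e)\cup\sigma(e)$.*

*Proof.* Induct on $\dim e$. Dimension zero is clear. Applying the inductive hypothesis to the proper faces of $e$, in order of decreasing dimension, gives $Y:=\pi^{-1}(\partial e)\searrow\sigma(\partial e)$.

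Let $v$ be the image under $\sigma$ of the barycentre of $e$. Then $P$ is the cone from $v$ over the union of its faces not containing $v$. This union contains $Y$. By (C1), $P\searrow v*Y\searrow Y\cup\sigma(e)$. ∎

A simplicial complex of bounded valence *collapses uniformly* to a subcomplex if it can be reduced to that subcomplex in finitely many steps $P\supset P'$ of the following kind:

- $P=P'\cup\bigcup_\nu A_\nu$, where the $A_\nu$ are subcomplexes with a bounded number of simplices;
- the sets $A_\nu\setminus P'$ are pairwise disjoint;
- $A_\nu\searrow A_\nu\cap P'$ for each $\nu$.

Let $T^{(j)}$ be the $j$-th barycentric subdivision of a complex $T$. For a subcomplex $\Gamma$, let $N_j(\Gamma)$ be the union of the closed simplices of $T^{(j)}$ that meet $\Gamma$.

**Lemma 2.3.** *Let $T$ be a triangulated PL manifold of bounded valence, possibly with boundary, that collapses uniformly to $\Gamma$. For all large $j$ there is a bi-Lipschitz homeomorphism $T\to N_j(\Gamma)$ that moves points a bounded distance.*

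*Proof.* We use two facts from PL topology.

(a) If a finite complex $A$ collapses to a subcomplex $A_0$, then $A^{(j)}$ collapses *simplicially* to $A_0^{(j)}$ for all large $j$.

Indeed, some subdivision of $A$ collapses simplicially, and some iterated derived subdivision of $A$ refines that subdivision [Ze, Chapters 1 and 3]. By Adiprasito–Benedetti [AB, Main Theorem 1(3)], if a pair collapses simplicially, then so does the first derived subdivision of any subdivision of it. Iterated derived subdivisions are isomorphic to barycentric ones, so (a) follows.

(b) Let $P'$ be obtained from a subcomplex $P\subset T$ by deleting a simplex $\tau$ and a free facet $\sigma$. Then there is a PL homeomorphism $N_2(P)\to N_2(P')$ that is the identity outside an arbitrarily small neighbourhood of the stars in $T^{(2)}$ of the barycentres of $\tau$ and $\sigma$.

This is Whitehead's shelling lemma: the two stars are balls, attached to the manifold $N_2(P')$ one after the other along boundary balls. See [Hu, Chapter II] and [RS, Lemma 3.25].

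The pairs $(A_\nu,A_\nu\cap P')$ have finitely many isomorphism types. By (a), after replacing $T$ by any sufficiently high barycentric subdivision, all their collapses are simplicial and of bounded length. They can be run in parallel, because the sets $A_\nu\setminus P'$ are disjoint. So $T$ is reduced to $\Gamma$ in finitely many rounds of simultaneous elementary collapses.

By bounded valence and greedy colouring, split each round into finitely many rounds in which the simplicial neighbourhoods of the deleted simplices are disjoint. Apply (b) in each of these neighbourhoods. There are finitely many local isomorphism types, and we choose one homeomorphism for each type. Each round is then bi-Lipschitz and moves points a bounded distance. Compose the rounds. ∎

## 3. A cover by polytopes

In Sections 3–5, $X$ is the vertex set of an infinite connected hyperbolic graph of bounded valence, and $f:X\to\mathbb H$ is a quasi-isometric embedding. Put $\Lambda=\partial f(\partial X)$. After a change of coordinates and a bounded perturbation, we assume that $\infty\in\Lambda$ and $f(X)\subset\mathcal N$. Write $f(s)=(u_s,t_s)$.

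The vertical rays above the points $f(s)$ stay uniformly close to $f(X)$. Hence there is $L\ge2$ such that each $s$ has a *parent* $s^+\in X$ with

$$2t_s\le t_{s^+}\le Lt_s,\qquad |u_{s^+}-u_s|_\infty\le Lt_s.\tag{3.1}$$

Put $c_1=\log L+2L\sqrt n$.

If geodesic triangles are $\delta$-slim and $m$ lies on a geodesic $[s,s']$, then for every $z$,
$$d(z,m)\le\max\{d(z,s),d(z,s')\}-\min\{d(m,s),d(m,s')\}+2\delta.$$
Apply this in $X$ and, using the Morse lemma, in $\mathbb H$. It shows that every sufficiently large $a$ has the following property. If $d(s,s')>a$ and $m$ is a middle vertex of $[s,s']$, then

$$\begin{aligned}d(z,m)&<\max\{d(z,s),d(z,s')\}&&(z\in X),\\ d(p,f(m))&\le\max\{d(p,f(s)),d(p,f(s'))\}-c_1-1&&(p\in\mathbb H).\end{aligned}\tag{3.2}$$

Fix such an $a\ge2$, and define the cube complex
$$K=\{x\in[0,1]^X:\ \operatorname{diam}\operatorname{supp}x\le a,\ \max_sx_s=1\}.$$
This is PL homeomorphic to the Rips complex with parameter $a$: send the barycentre of each simplex to the indicator function of its vertex set. For a cube $Q$ of $K$, let $\operatorname{supp}Q$ be the support of its interior points. For $Z\subset X$, put $K[Z]=\{x\in K:\operatorname{supp}x\subset Z\}$.

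Set
$$D_0=[-1,1]^n\times[\tfrac12,2]\subset\mathbb H,\qquad R=\operatorname{diam}D_0+\sup_{d(s,s')\le a}d(f(s),f(s')),\qquad\lambda=e^R.$$
Choose a polytope $B'$ between the closed hyperbolic balls $\bar B(o,R+c_1)$ and $\bar B(o,R+c_1+1)$. Define
$$B=B'\cap\{\lambda t\ge\max(1,|u|_\infty-L)\},\qquad B_s=\alpha_{f(s)}(B),\qquad C=\bigcup_sB_s.$$
On $\bar B(o,R)$ we have $\lambda t\ge1$ and $|u|\le t\sinh R$. Therefore

$$\bar B(f(s),R)\subset B_s\subset\bar B(f(s),R+c_1+1).\tag{3.3}$$

The family $\{B_s\}$ is locally finite. For $p\in C$, put $Z_p=\{s:p\in B_s\}$. These sets have uniformly bounded diameter.

**Lemma 3.1.** *There is a Euclidean Lipschitz function $h:\mathbb R^n\to[0,\infty)$ with zero set $\Lambda\setminus\{\infty\}$ such that $C=\{(u,t)\in\mathbb H:t\ge h(u)\}$. In particular, $C$ is a PL manifold.*

*Proof.* Put $h_s(u)=\lambda^{-1}\max(t_s,|u-u_s|_\infty-Lt_s)$, so that $B_s\subset\{t\ge h_s(u)\}$.

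Conversely, suppose $t\ge h_s(u)$. If $Lt_s\le\lambda t$, then (3.1) gives $t\ge h_{s^+}(u)$. Passing to parents finitely many times, we may assume $t_s\le\lambda t<Lt_s$. Then $|u-u_s|_\infty\le2Lt_s$. A vertical segment followed by a horizontal one joins $(u,t)$ to $f(s)$ with length at most $R+c_1$. Thus $(u,t)\in B_s$.

Since $C$ is closed in $\mathbb H$, it is the epigraph of $h=\inf_sh_s$. We have $h(u)=0$ exactly when $f(s_i)\to(u,0)$ for some sequence $s_i$. Finally, $C$ is a polyhedron, so $h$ is PL where it is positive, and $(u,t)\mapsto(u,t-h(u))$ gives boundary charts. ∎

**Lemma 3.2.** *For $p\in C$, the cube $[0,1]^{Z_p}$ collapses to $K[Z_p]$.*

*Proof.* The cube collapses to its boundary ball $\{\max_s x_s=1\}$, which corresponds to the full simplex on $Z_p$. It remains to collapse this simplex to the Rips complex on $Z_p$. Delete the edges of length greater than $a$ one at a time, longest first, together with the simplices containing them.

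Suppose $\{s,s'\}$, of length $\ell$, is about to be deleted. The current complex is flag. Its edges have length at most $\ell$, and every pair at distance less than $\ell$ is an edge. Let $m$ be as in (3.2). By (3.2) and (3.3), $m\in Z_p$. By the first inequality in (3.2), $m$ can be added to every simplex containing $\{s,s'\}$. The link of this edge is therefore a cone, and the deletion is a collapse. ∎

## 4. Thickening by colours

By greedy colouring, choose $c:X\to\{1,\dots,\kappa\}$ that is injective on each $Z_p$ and on each set of diameter at most $3a$. Let $k\ge\kappa$ be arbitrary. For finitely supported $x$, put $c(x)=\sum_sx_s\mathbf e_{c(s)}\in\mathbb R^k$.

Let $\psi:\mathbb R\to[0,1]$ equal $0$ on $(-\infty,\frac13]$, equal $1$ on $[\frac23,\infty)$, and be affine in between. Let $\Psi$ apply $\psi$ to each coordinate. Define
$$V=\{(x,y)\in K\times[-\tfrac13,\tfrac43]^k:\ c(x)=\Psi(y)\}.$$
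For a cube $Q$ of $K$, the coordinate $y$ identifies $Q^+=\{(x,y)\in V:x\in Q\}$ with the box $c(Q)+[-\frac13,\frac13]^k$. We measure lengths in $V$ using $y$.

The grid $\frac13\mathbb Z^k$ makes $V$ a cube complex, and we triangulate it barycentrically. The map $z\mapsto\hat z=(\Psi(z),c(z))$ is a PL embedding of $K$ onto a subcomplex $\hat K\subset V$.

Let $S(x)$ be the closed $a$-neighbourhood of $\operatorname{supp}x$. It has diameter at most $3a$, and it contains the support of every cube that comes sufficiently close to $x$. So, near any point over $x$, the coordinate $y$ identifies $V$ with a relatively open subset of

$$c(K[S(x)])+[-\tfrac13,\tfrac13]^k.\tag{4.1}$$

**Lemma 4.1.** *$V$ is a PL $k$-manifold, $\hat K$ lies in its interior, and $V$ collapses uniformly to $\hat K$.*

*Proof.* Among the sides of the boxes, $-\frac13$ and $\frac23$ occur only as left endpoints, and $\frac13$ and $\frac43$ only as right endpoints. Translate a given point of $V$ to the origin and reflect suitable coordinates. Each box containing the point is then locally defined by some of the inequalities $y_j\le0$. A union of such sets is either $\mathbb R^k$ or the region below a PL graph in the direction $(1,\dots,1)$. So $V$ is a PL manifold. Also $c(Q)$ lies in the interior of its box.

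Let $V_j$ be the union of the sub-boxes $c(Q)+([-\frac13,\frac13]^j\times\{0\})$ of the $Q^+$. Thus $V_0=\hat K$ and $V_k=V$. In the model (4.1), a line parallel to $\mathbf e_j$ meets $V_{j-1}$ in a union of faces of $[0,1]$. It meets $V_j$ in the closed $\frac13$-neighbourhood of that union.

The cubes of $V_j$ not in $V_{j-1}$ therefore come in pairs $e\times J$ and $e\times\{t\}$, where $J$ is an interval of length $\frac13$ joining $0$ or $1$ to $t$. Collapsing these pairs in order of decreasing dimension is a uniform collapse of $V_j$ to $V_{j-1}$. ∎

The group will act on a round version of $V$. For $i\in\{2,\infty\}$, put
$$\rho_i(x,y)=\min\Big\{\tfrac13,\ \min_{Q\ni x}\operatorname{dist}_{\ell^i}(y,c(Q))\Big\}.$$
In the model (4.1), any cube within distance $\frac13$ of $y$ contains $\Psi(y)$. So $\rho_i$ is locally the truncated distance to a fixed set, and it is Lipschitz. Put
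$$\varepsilon=\frac1{4\sqrt k},\qquad U=\{\rho_2\le\varepsilon\}.$$
Note that $U$ depends only on $X,a,c,k$.

**Lemma 4.2.** *There is a bi-Lipschitz homeomorphism $V\to U$ that moves points a bounded distance.*

*Proof.* Every box is forward invariant under the flow of $\dot y=\Psi(y)-y$. These flows agree on intersections of boxes, so they define maps $\phi_t:V\to V$ for $t\ge0$. If $\phi_t(x,y)=\phi_t(x',y')$, then $y=y'$ and $x,x'$ lie in intersecting cubes. Hence $x=x'$. So $\phi_t$ is a bi-Lipschitz homeomorphism onto $\{\rho_\infty\le e^{-t}/3\}$, and we may replace $V$ by $V'=\{\rho_\infty\le\varepsilon\}$.

Within distance $\frac13$ of $0$ or $1$, each coordinate contracts to that point at rate $e^{-t}$. Therefore $\rho_i\circ\phi_t=e^{-t}\rho_i$ wherever $\rho_i<\frac13$. On $V'$ we have $\rho_\infty\le\rho_2\le\sqrt k\,\rho_\infty\le\frac14$.

Thus $\ell=\rho_2/\rho_\infty\in[1,\sqrt k]$ is constant on each flow line in $V'\setminus\hat K$, and the line is parametrised by $\rho_2\in(0,\ell\varepsilon]$. In this parameter, fix $(0,\varepsilon/2]$ and map $[\varepsilon/2,\ell\varepsilon]$ affinely onto $[\varepsilon/2,\varepsilon]$. This gives a homeomorphism $V'\to U$. Both it and its inverse are given by flowing for a bounded Lipschitz time, so it is bi-Lipschitz. ∎

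## 5. The stable equivalence

**Proposition 5.1.** *There is a bi-Lipschitz homeomorphism $\Xi:U\times D_0\to C\times I^k$ such that the $C$-coordinate of $\Xi(x,y,q)$ is at uniformly bounded distance from $f(\operatorname{supp}x)$.*

*Proof.* By Lemma 4.2 we may replace $U$ by $V$. Put $M=C\times I^k$. We embed $V\times D_0$ in $M$ and show that both manifolds collapse uniformly to the same complex.

*The embedding.* Send each vertex $(x,y)$ of the triangulation of $V$ to $f(s)$, for some $s\in\operatorname{supp}x$. Extend affinely to $F:V\to\mathbb H$. Then $F(Q^+)$ lies in the convex hull of $f(\operatorname{supp}Q)$. By (3.3) and the choice of $R$,

$$\alpha_{F(v)}(D_0)\subset B_Q:=\bigcap_{s\in\operatorname{supp}Q}B_s\qquad(v\in Q^+).\tag{5.1}$$

Define
$$\Theta:V\times D_0\to M,\qquad\Theta(x,y,q)=(\alpha_{F(x,y)}(q),y).$$
If $\Theta(x,y,q)=(p,y)$, then $\operatorname{supp}x\subset Z_p$. Since $c$ is injective on $Z_p$, the equation $c(x)=\Psi(y)$ determines $x$, and then $p$ determines $q$. So $\Theta$ is injective. It is also proper, hence a homeomorphism onto a closed set $W$.

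Write $F=(u_F,t_F)$. Over a simplex $e$ of $V$, the set $W_e=\Theta(e\times D_0)$ is the polytope given by
$$y\in e,\qquad |u-u_F(y)|_\infty\le t_F(y),\qquad\tfrac12t_F(y)\le t\le2t_F(y).$$
The map $e\times D_0\to W_e$ is a diffeomorphism. By (2.1), only finitely many such maps occur up to the isometries $\alpha_p$. Hence $\Theta$ is bi-Lipschitz.

In $W$, each coordinate of $(u,t)$ ranges between two PL functions on $V$ that never agree. Subtracting the active bounds identifies $W$ locally, and piecewise linearly, with the product of $V$ and some lines and half-lines. So $W$ is a PL manifold. By Lemma 4.1 and invariance of domain, it is a neighbourhood in $M$ of
$$\Gamma=\Theta(\hat K\times\{o\}).$$

*The triangulation.* By Lemma 2.1, choose a triangulation $T_0$ of $C$ of finite type in which all the $B_s$ are subcomplexes. The following polytopes form a family of finite type:

- $W_e$ and $\Theta(e\times\{o\})$, for simplices $e$ of $V$;
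- $B_Q\times c(e)$, for simplices $e$ of $K\cong\hat K$, where $Q$ is the smallest cube containing $e$;
- the products of simplices of $T_0$ with $I^k$ and with the faces of $[0,1]^k$.

Choose a triangulation $T$ of $M$ of finite type in which all of them are subcomplexes.

*$W$ collapses uniformly to $\Gamma$.* Apply Lemma 2.2 to the maps $W_e\to e$, in order of decreasing dimension, treating all simplices of one dimension simultaneously. This collapses $W$ uniformly to $\Theta(V\times\{o\})$, a PL copy of $V$. Then apply Lemma 4.1.

*$M$ collapses uniformly to $\Gamma$.* Consider
$$\Sigma=\{(p,c(z)):p\in C,\ z\in K[Z_p]\}=\bigcup_QB_Q\times c(Q).$$
On the interior of a simplex $e$ of $T_0$, the set $Z_p$ is a constant set $Z_e$. By Lemma 3.2,
$$I^k\searrow c([0,1]^{Z_e})\searrow c(K[Z_e]).$$
By (C2), $e\times I^k\searrow(\partial e\times I^k)\cup(e\times c(K[Z_e]))$. Performing these collapses in order of decreasing $\dim e$ collapses $M$ uniformly to $\Sigma$.

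The map $\Sigma\to K$, $(p,c(z))\mapsto z$, is well defined because $c$ is injective on $Z_p$. Its fibre over an interior point of $Q$ is $B_Q$. By (5.1), $z\mapsto(F(\hat z),c(z))$ is a section. This section is affine on each simplex, and its image is $\Gamma$. Apply Lemma 2.2 to the maps $B_Q\times c(e)\to e$, again in order of decreasing dimension. This collapses $\Sigma$ uniformly to $\Gamma$.

*Conclusion.* Since the subcomplex $W$ is a neighbourhood of $\Gamma$, the set $N_j(\Gamma)$ is the same in $W$ as in $M$. For large $j$, Lemma 2.3 gives bi-Lipschitz homeomorphisms $W\to N_j(\Gamma)\to M$ that move points a bounded distance. Compose them with $\Theta$. ∎

## 6. The group action

Now let $X=G$, with a left-invariant word metric. The group acts properly and cocompactly on $K$ by $(gx)_s=x_{g^{-1}s}$.

**Proposition 6.1.** *For some $k\ge\kappa$ there is a map $A:G\times K\to O(k)$ such that:*

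1. *$A(gg',x)=A(g,g'x)A(g',x)$;*
2. *the maps $A(g,\cdot)$ have a common Lipschitz constant;*
3. *$A(g,x)\mathbf e_{c(s)}=\mathbf e_{c(gs)}$ whenever $x\in Q$ and $s\in\operatorname{supp}Q$.*

*Proof.* We use two elementary facts about orthogonal projections of a Hilbert space.

- **(P1)** If a self-adjoint operator is within $\frac1{10}$ of a projection $\pi$, then its spectral projection for $(\frac12,\infty)$ is within $\frac15$ of $\pi$.
- **(P2)** If $\|\pi-\pi'\|\le\frac12$, then $\pi'\pi(1-(\pi-\pi')^2)^{-1/2}$ maps the range of $\pi$ isometrically onto the range of $\pi'$.

Both constructions are smooth, with bounded derivative, in the stated ranges.

*Step 1: an equivariant bundle.* Define $\nu(x)=x/\sum_sx_s$ and $\bar f(x)=\sum_s\nu(x)_sf(s)$. The map $\bar f:K\to\mathbb H$ is Lipschitz.

For $p\in\mathcal N$, choose $s(p)\in G$ with $f(s(p))$ nearest to $p$. Take a uniformly Lipschitz partition of unity $(\chi_p)_{p\in\mathcal N}$ on $\mathbb H$, supported in balls of fixed radius about the points $p$. Put $\gamma=\sum_p\chi_p\delta_{s(p)}$.

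Nearest-point projection to the quasiconvex set $f(G)$ is coarsely Lipschitz. So $\gamma$ is a Lipschitz map into the Rips complex $P$ of probability vectors whose support has diameter at most $a'$, for some $a'$. Enlarge $a'$ so that $P$ also contains every segment $[\nu(x),\gamma(\bar f(x))]$.

Lück and Oliver [LO, Corollary 2.7] prove the following: a finite-dimensional proper $G$-CW complex with stabilisers of bounded order carries a $G$-vector bundle whose fibres are nonzero multiples of the regular representations of the stabilisers. Apply this to $P$, and let $E^0$ be the underlying real bundle. If $G$ is torsion-free, a trivial line bundle will do.

Give $E^0$ an invariant inner product. Choose finitely many compactly supported sections whose translates span all fibres. Taking inner products with these translates embeds $E^0$ equivariantly in $P\times\mathcal H$, where $\mathcal H$ is a finite sum of copies of $\ell^2(G)$.

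The projections onto the fibres are norm continuous and equivariant, hence uniformly continuous. Interpolate them affinely on a fine barycentric subdivision and apply (P1) and (P2). We may thus assume that $E^0_x=\pi(x)\mathcal H$, where $\pi$ is an equivariant Lipschitz family of projections. From now on we use the inner product of $\mathcal H$.

*Step 2: $\nu^*E^0$ has a Lipschitz orthonormal frame on $K$.* The frame need not be equivariant.

Approximate $\pi\circ\gamma$ using a smooth, uniformly Lipschitz partition of unity with small supports and bounded multiplicity, and apply (P1). This gives a smooth family of projections $\pi'$ on $\mathbb H$ with $\|\pi'-\pi\circ\gamma\|\le\frac15$ and $\|d\pi'\|\le b$, for some $b$.

The connection $\nabla=\pi'd$ on its range has curvature $\pi'\,d\pi'\wedge d\pi'$, of norm at most $2b^2$. Transport an orthonormal basis at $o$ along radial geodesics, and let $v$ be one of the resulting sections. Then $\nabla v$ vanishes in the radial direction. Differentiating in a unit-speed angular parameter $\theta$ gives, at radius $r$,
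$$|\nabla_\theta v|\le2b^2\int_0^r\sinh t\,dt\le2b^2\sinh r=2b^2|\partial_\theta|.$$
Hence $dv=\nabla v+(d\pi')v$ is bounded.

By (P2), the range of $\pi\circ\gamma\circ\bar f$ has a Lipschitz orthonormal frame. Divide the linear homotopy from $\gamma\circ\bar f$ to $\nu$ into finitely many short steps, and apply (P2) at each step. This proves the claim. We now write $E^0$ for $\nu^*E^0$.

*Step 3: locally orthonormal translates.* For a section $\eta$ and $s\in G$, put $\eta_s(x)=s\,\eta(s^{-1}x)$. We claim that some finite sum $E$ of copies of $E^0$ has a compactly supported Lipschitz section $\eta$ such that

$$\{\eta_s(x):s\in S(x)\}\ \text{ is orthonormal for every }x\in K.\tag{6.1}$$

Let $K_1$ be the closure of $\{x:x_1>0\}$, where $1$ is the identity of $G$. Let $S_1$ be the ball of radius $2a$ about $1$. Then $K_1$ is compact, and $S(x)\subset S_1$ for $x\in K_1$.

Fix $x\in K_1$ and a unit vector $(\mu_s)\in\mathbb R^{S_1}$, and choose $s_0$ with $\mu_{s_0}\ne0$. Choose $v\in E^0_x$ whose translates under the stabiliser $G_x$ are linearly independent. Take a compactly supported Lipschitz section $\theta$ that equals $s_0^{-1}v$ at $s_0^{-1}x$ and vanishes at the other points of $S_1^{-1}x$. Then
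$$\sum_{s\in S_1}\mu_s\theta_s(x)=\sum_{s\in S_1\cap G_xs_0}\mu_s\,ss_0^{-1}v\ne0.$$
This is an open condition on $(x,\mu)$, so finitely many sections suffice for all pairs. Combine them into one section $\theta$ of a finite sum $E$. The map $T_x:\mathbb R^{S_1}\to E_x$, $\mu\mapsto\sum\mu_s\theta_s(x)$, is then injective for all $x\in K_1$.

Let $T_x^\perp$ be the projection of $E_x$ onto the orthogonal complement of the image of $T_x$. Put $Y_0(x)=(T_xT_x^*+T_x^\perp)^{-1}$, so that $T_x^*Y_0(x)T_x$ is the identity. Define
$$Y(x)=\sum_{g\in\operatorname{supp}x}\nu(x)_g\;g\,Y_0(g^{-1}x)\,g^{-1}.$$
This family of operators on $E$ is equivariant, Lipschitz and uniformly positive. If $s\in S(x)$ and $g\in\operatorname{supp}x$, then $g^{-1}s\in S_1$. Hence $\langle Y(x)\theta_s(x),\theta_{s'}(x)\rangle=\delta_{ss'}$ for $s,s'\in S(x)$. So $\eta=Y^{1/2}\theta$ satisfies (6.1).

*Step 4: rotating the sections to the colours.* Let $r$ be the rank of $E$. Step 2 gives a Lipschitz family of isometries $\tau(x):\mathbb R^r\to E_x$. Put $k=\kappa+r$ and
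$$A_0(g,x)=\mathrm{id}_{\mathbb R^\kappa}\oplus\tau(gx)^*g\,\tau(x).$$
This satisfies (1). It also satisfies (2), because $g$ acts isometrically on both $K$ and the ambient Hilbert space.

Put $\beta_s(x)=\max\{x_{s'}:d(s,s')\le a\}$. This is positive exactly when $s\in S(x)$. It equals $1$ when $x\in Q$ and $s\in\operatorname{supp}Q$.

For $s\in S(x)$, consider the plane spanned by $\tau(x)^*\eta_s(x)\in\mathbb R^r$ and $\mathbf e_{c(s)}\in\mathbb R^\kappa$. These planes are mutually orthogonal, by (6.1) and the injectivity of $c$ on $S(x)$. Let $J(x)\in O(k)$ rotate each plane through the angle $\frac\pi2\beta_s(x)$, from the first vector towards the second, and fix the orthogonal complement.

The operator $J(x)-\mathrm{id}$ is a sum of boundedly many uniformly Lipschitz terms, the $s$-th of which vanishes where $\beta_s=0$. So $J$ is Lipschitz. Set
$$A(g,x)=J(gx)A_0(g,x)J(x)^{-1}.$$
Properties (1) and (2) persist. Property (3) follows from $g\eta_s(x)=\eta_{gs}(gx)$. ∎

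**Corollary 6.2.** *For this $k$, the formula $g(x,y)=(gx,A(g,x)y)$ defines a faithful, properly discontinuous, cocompact, uniformly bi-Lipschitz action of $G$ on $U$.*

*Proof.* Let $(x,y)\in U$. Then $y=c(z)+w$, where $x$ and $z$ lie in a cube $Q$ and $|w|\le\varepsilon$. By property (3),
$$y':=A(g,x)y=c(gz)+A(g,x)w.$$
By (3) and orthogonality, $y'_{c(gs)}=y_{c(s)}$ for $s\in\operatorname{supp}Q$. All other coordinates of $y'$ have absolute value at most $\varepsilon<\frac13$. Hence $\Psi(y')=c(gx)$ and $\operatorname{dist}(y',c(gQ))\le\varepsilon$. So $(gx,y')\in U$.

Property (1) makes this an action. Since $y$ is bounded and $x$ is a Lipschitz function on $V$, property (2) gives a common Lipschitz constant for all group elements. The projection $U\to K$ is proper, surjective and equivariant, which gives the remaining assertions. ∎

## 7. Proofs of the theorems

### The boundary model

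Rescale $I$ to $D=[-1,1]$. For $m\ge1$, define
$$\Phi:\partial(C\times D^m)\to\mathbb R^{n+m}\setminus\Lambda,\qquad\Phi(u,t,w)=(u,tw).$$
By Lemma 3.1, the boundary consists of the points with $t=h(u)$ or $|w|_\infty=1$. So $\Phi$ is a homeomorphism, with inverse
$$z=(u,\zeta)\mapsto\big(u,H(z),\zeta/H(z)\big),\qquad H(z)=\max\{h(u),|\zeta|_\infty\}.$$
The function $H$ is Euclidean Lipschitz, $w$ is bounded, and $d\zeta=t\,dw+w\,dt$. Therefore:

**(B1)** *$\Phi$ is bi-Lipschitz from the product metric to the conformal metric $|dz|/H(z)$.*

Suppose $m\ge k$. Through $\Phi$ and $\Xi\times\mathrm{id}$, each $z\in\mathbb R^{n+m}\setminus\Lambda$ determines a point $x(z)\in K$. Choose $s(z)\in\operatorname{supp}x(z)$. By Proposition 5.1, $f(s(z))$ is at bounded distance from $(u,H(z))$.

For $\xi\in\Lambda$, including $\xi=\infty$, the formula for $H$ shows that $z_i\to\xi$ if and only if $(u_i,H(z_i))\to\xi$. Therefore:

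**(B2)** *For $\omega\in\partial X$, we have $z_i\to\partial f(\omega)$ if and only if $s(z_i)\to\omega$.*

We also use a removability theorem [Vä, Theorem 35.1]. A homeomorphism of $S^N$ that is quasiconformal off a closed set of $\sigma$-finite $(N-1)$-dimensional measure is quasiconformal, with the same bound. This applies to $\Lambda\subset S^n$ whenever $N>n$.

### Proof of Theorem A

Let $G$ act on $U$ by Corollary 6.2, and trivially on $D_0$. Use $\Xi$ to transfer the action to $C\times D^k$. For $m\ge k+1$, extend it to $C\times D^m$ as follows. On the $(k+1)$-st factor $D$, an element acts by $-1$ if it reverses the orientation of $C\times D^k$, and trivially otherwise. On later factors it acts trivially.

The resulting action preserves orientation. Its restriction to the boundary is faithful, properly discontinuous, cocompact and uniformly bi-Lipschitz.

Transfer this boundary action to $S^{n+m}\setminus\Lambda$ by $\Phi$, and let $G$ act on $\Lambda$ through $\partial f$. Since $x(gz)=gx(z)$, we have $d(s(gz),gs(z))\le a$. By (B2), each $g$ is continuous at the points of $\Lambda$. So we have an action by homeomorphisms of $S^{n+m}$. By (B2) and proper discontinuity, orbits of points outside $\Lambda$ accumulate exactly on $\Lambda$.

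By (B1), there is $\ell$ such that every $g$ is $\ell$-bi-Lipschitz for the continuous conformal metric $|dz|/H$. Thus $g$ is locally bi-Lipschitz off $\Lambda$, with linear dilatation at most $\ell^2$. By removability, the action is uniformly quasiconformal on the whole sphere.

Given $N\ge n+k+1$, take $m=N+1-n$. The last coordinate $w_m=\zeta_m/H$ is $G$-invariant. So the action on $S^{N+1}$ preserves both $\mathbb H^{N+1}=\{\zeta_m>0\}$ and $S^N$. On $S^N$ it is the action constructed with $m-1$ in place of $m$. This proves (1) and (2).

The hyperbolic length element on $\mathbb H^{N+1}$ is
$$\frac{|dz|}{\zeta_m}=\frac1{w_m}\cdot\frac{|dz|}H.$$
Since $w_m$ is invariant, every $g$ is $\ell$-bi-Lipschitz for the hyperbolic metric as well.

Finally, choose $z_0$ with $w_m=1$. Then $gz_0=(u,tw',t)$ for some $w'\in D^{m-1}$. This point is at bounded distance from $(u,0,t)$, hence from $f(gs(z_0))$, hence from $f(g)$. By the uniform Lipschitz bound, every other orbit map is also at bounded distance from $f$. This proves (3). ∎

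### Proof of Theorem B

Quasiconformal homeomorphisms of $\mathbb R^N$ are power quasisymmetric [He, Chapter 11]. This gives necessity.

Conversely, let $\varphi$ be power quasisymmetric. Passing to the closure, we may assume that $E_1=E$ is compact, and we may assume it has at least two points. Put $E_2=\varphi(E_1)$.

The sets $E_i\times(0,\operatorname{diam}E_i]\subset\mathbb H$ are the hyperbolic cones of Bonk and Schramm, up to a bounded additive change of metric. By [BS, Theorem 7.4], a power quasisymmetry induces a quasi-isometry of these cones, with boundary map $\varphi$. Attach an upward vertical ray to the top of each cone, and extend the map isometrically over the rays. This gives a quasi-isometry $Y_1\to Y_2$ between quasiconvex subsets of $\mathbb H$. Its boundary map is $\varphi$ on $E_1$ and fixes $\infty$.

Take a maximal $1$-separated set $X\subset Y_1$, and join points whose distance is below a sufficiently large constant. The result is a hyperbolic graph of bounded valence. It has two quasi-isometric embeddings $f_1,f_2$ in $\mathbb H$, with limit sets $E_i\cup\{\infty\}$ and with $\partial f_2=\varphi\circ\partial f_1$.

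Choose $a$, and then $c$ and $k$, to work for both embeddings. The manifold $U$ is then the same for both. Proposition 5.1 gives a bi-Lipschitz homeomorphism
$$\Xi_2\Xi_1^{-1}:C_1\times D^k\to C_2\times D^k.$$
Restrict it to the boundary. By (B1), (B2) and removability, we obtain a quasiconformal homeomorphism of $S^{n+k}$ that fixes $\infty$ and extends $\varphi$. ∎

## References

[AB] K. Adiprasito, B. Benedetti, *Barycentric subdivisions of convex complexes are collapsible*, Discrete Comput. Geom. 64 (2020); arXiv:1709.07930.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BS] M. Bonk, O. Schramm, *Embeddings of Gromov hyperbolic spaces*, Geom. Funct. Anal. 10 (2000).

[FL] F. T. Farrell, J.-F. Lafont, *EZ-structures and topological applications*, Comment. Math. Helv. 80 (2005).

[FS] M. Freedman, R. Skora, *Strange actions of groups on spheres*, J. Differential Geom. 25 (1987).

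[He] J. Heinonen, *Lectures on Analysis on Metric Spaces*, Springer, 2001.

[Hu] J. F. P. Hudson, *Piecewise Linear Topology*, Benjamin, 1969.

[Ka1] M. Kapovich, *Problems on boundaries of groups and Kleinian groups*, problem list from the 2005 AIM workshop, math.ucdavis.edu/~kapovich/EPR/problems.pdf.

[Ka2] M. Kapovich, *Kleinian groups in higher dimensions*, Progr. Math. 265, Birkhäuser.

[Ka3] M. Kapovich, *Representations of polygons of finite groups*, Geom. Topol. 9 (2005).

[LO] W. Lück, B. Oliver, *The completion theorem in K-theory for proper actions of a discrete group*, Topology 40 (2001).

[Ma] G. J. Martin, *Discrete quasiconformal groups that are not the quasiconformal conjugates of Möbius groups*, Ann. Acad. Sci. Fenn. Ser. A I Math. 11 (1986).

[RS] C. Rourke, B. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.

[Tu1] P. Tukia, *A quasiconformal group not isomorphic to a Möbius group*, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).

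[Tu2] P. Tukia, *On quasiconformal groups*, J. Analyse Math. 46 (1986).

[Vä] J. Väisälä, *Lectures on n-Dimensional Quasiconformal Mappings*, Lecture Notes in Math. 229, Springer, 1971.

[Ve] V. Vellis, *Quasisymmetric extension on the real line*, arXiv preprint, 2015; Proc. Amer. Math. Soc. 146 (2018).

[Ze] E. C. Zeeman, *Seminar on Combinatorial Topology*, IHÉS, 1963.
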